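\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\Eaff}{\mathcal E_{\rm aff}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[The Bahri--Coron theorem for the $p$-Laplacian]{The Bahri--Coron Theorem for the Critical $p$-Laplacian, and Its Failure for the Affine Sobolev Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

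\begin{document}

\begin{abstract}
We prove that $-\Delta_pu=u^{p^*-1}$ has a positive solution with zero boundary values for every $1<p<n$ and every bounded Lipschitz domain with nonzero integral homology in some positive degree. Bahri and Coron proved this for $p=2$ and homology with $\mathbb Z_2$ coefficients. Our result holds for every smooth uniformly convex anisotropy. For the affine energy of Lutwak--Yang--Zhang we show that it is false in each dimension $n\ge3$, and that the topology can instead force Palais--Smale sequences which do not split into affine extremals.

\medskip
\noindent{\bf Key words:} Critical $p$-Laplace equation, Affine Sobolev inequality, Bubbling, Topology of the domain.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and $1<p<n$, and put $p^*=np/(n-p)$ and $p'=p/(p-1)$. We write $\|\cdot\|_r$ for the norm of $L^r(\R^n)$ and $\langle\cdot\rangle$ for the mean over $\xi\in\mathbb S^{n-1}$. With
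\[
A_\xi(u)=\int_{\R^n}|\partial_\xi u|^p\,dx,\qquad
\Eaff(u)^p=\langle|\xi_1|^p\rangle^{-1}\bigl\langle A_\xi(u)^{-n/p}\bigr\rangle^{-p/n},
\]
the sharp inequalities of Aubin \cite{Au}, Talenti \cite{Ta} and Lutwak, Yang, and Zhang \cite{LYZ} read
\begin{equation}\label{eq:sob}
S\|u\|_{p^*}^p\le\Eaff(u)^p\le\|\nabla u\|_p^p,\qquad u\in\dot W^{1,p}(\R^n).
\end{equation}
Here $S$ is the best constant both for the classical and for the affine energy.

Both Sobolev quotients are now well understood near their common infimum. Sharp stability is due to Bianchi and Egnell \cite{BE} for $p=2$ and to Figalli and Zhang \cite{FZ} for all $p$. In the affine case it was proved by Fan, Li, and Zhang \cite{FLZ1} and by Frank, Li, and Yang \cite{FLY} for $p\ge2$, and by Fan, Li, and Zhang \cite{FLZ2} for $1<p<2$. Almost critical points near one extremal are treated in \cite{LZ,ACG,FLY}. For $p=2$, sums of several extremals are treated in \cite{FG,DSW}.

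We study the two quotients above the infimum, on a bounded domain $\Omega\subset\R^n$. Domains are always connected. The infimum is then not attained, and the basic question is whether there is any positive critical point. For the classical quotient this means solving
\begin{equation}\label{eq:main}
-\Delta_pu=u^{p^*-1},\quad u>0\quad\text{in }\Omega,\qquad u\in W_0^{1,p}(\Omega).
\end{equation}
Pohozaev's identity excludes solutions on smooth star-shaped domains; see \cite{GV}. For $p=2$, Struwe \cite{St} described the loss of compactness and Coron \cite{Co} found a solution when $\Omega$ has a small hole. Bahri and Coron \cite{BC} then proved that a solution exists whenever $\Omega$ is smooth and $H_j(\Omega;\mathbb Z_2)\ne0$ for some $j\ge1$. Brezis \cite{Br} asked whether it suffices that $\Omega$ is not contractible.

For $p\ne2$, the compactness theory is due to Mercuri and Willem \cite{MW}. The positive entire solutions of finite energy were classified in \cite{DMMS,Ve,Sc}, and for anisotropic equations in \cite{CFR}. Solutions of \eqref{eq:main} were found by Mercuri and Pacella \cite{MP} on symmetric domains and by Mercuri, Sciunzi, and Squassina \cite{MSS} on domains with a small hole. To our knowledge, the Bahri--Coron theorem has not been established for any $p\ne2$. Its proof requires sharp control of the interaction of arbitrarily many bubbles, which in \cite{BC} comes from the linearity of the Laplacian.

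The affine problem on domains was studied in \cite{ST,HJM}. The first variation of $\Eaff^p/p$ at $u\neq0$ is $-\Delta_p^{H_u}u$, where $\Delta_p^Hu=\dv\bigl(\nabla(H^p/p)(\nabla u)\bigr)$ and $H_u$ is the norm
\begin{equation}\label{eq:Hu}
H_u(\zeta)^p=\langle|\xi_1|^p\rangle^{-1}\bigl\langle A_\xi(u)^{-n/p}\bigr\rangle^{-\frac{n+p}n}\bigl\langle A_\xi(u)^{-\frac{n+p}p}|\xi\cdot\zeta|^p\bigr\rangle .
\end{equation}
The affine counterpart of \eqref{eq:main} is therefore
\begin{equation}\label{eq:aff}
-\Delta_p^{H_u}u=u^{p^*-1},\quad u>0\quad\text{in }\Omega,\qquad u\in W_0^{1,p}(\Omega).
\end{equation}

\subsection*{Main results and comparison with earlier work}

We call $\Omega$ \emph{non-acyclic} if $H_j(\Omega;\mathbb Z)\ne0$ for some $j\ge1$.

\begin{theorem}\label{thm:1}
Let $n\ge2$ and $1<p<n$. Problem \eqref{eq:main} has a solution on every non-acyclic bounded Lipschitz domain $\Omega\subset\R^n$.
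\end{theorem}

No symmetry and no smallness of holes is assumed. Even for $p=2$ the hypothesis is weaker than that of \cite{BC}, because odd torsion suffices. An example is a regular neighborhood in $\R^5$ of a circle with a disc attached by a map of degree three. The theorems of Hurewicz and Whitehead give the following answer to Brezis's question for simply connected domains.

\begin{corollary}
Let $1<p<n$. If a bounded Lipschitz domain is simply connected and not contractible, then \eqref{eq:main} has a solution on it.
\end{corollary}

We obtain Theorem~\ref{thm:1} from a more general statement. Lower order terms were considered for $p=2$, on manifolds, by Bahri and Brezis \cite{BB}.

\begin{theorem}\label{thm:2}
Let $\Omega$ be as in Theorem~\ref{thm:1}. Let $H$ be a norm of class $C^2$ on $\R^n\setminus\{0\}$, with $D^2(H^2)$ positive definite there. Let $a\in L^\infty(\Omega)$, and assume that $a\le0$ or $n<p^2$. Suppose that, for some $c>0$,
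\[
E(u):=\int_\Omega\bigl(H(\nabla u)^p+a|u|^p\bigr)dx\ge c\|\nabla u\|_p^p\qquad\text{for all }u\in W_0^{1,p}(\Omega).
\]
Then there is a solution of
\begin{equation}\label{eq:gen}
-\Delta_p^Hu+au^{p-1}=u^{p^*-1},\quad u>0\quad\text{in }\Omega,\qquad u\in W_0^{1,p}(\Omega).
\end{equation}
\end{theorem}

Thus topology produces a solution for each fixed anisotropy. It need not produce one with $H=H_u$. In the next theorem, a \emph{bubbling} sequence is one that is asymptotic to a sum of weakly interacting affine extremals. Precise definitions are in Section~\ref{sec:setting}.

\begin{theorem}\label{thm:3}
Let $n\ge2$ and $1<p<n$.
\begin{enumerate}
\item[(i)] Let $\Omega$ be a bounded $C^1$ domain with outer normal $\nu$. If some affine vector field $F(x)=Bx+b$ satisfies $F\cdot\nu\le0$ and $F\cdot\nu\not\equiv0$ on $\partial\Omega$, then \eqref{eq:aff} has no solution. In particular, for $n\ge3$ and $1\le j\le n-2$ there is a smooth bounded domain, homotopy equivalent to $\mathbb S^j$, on which \eqref{eq:aff} has no solution.
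\item[(ii)] On every non-acyclic bounded Lipschitz domain, the affine Sobolev quotient has a Palais--Smale sequence with no bubbling subsequence.
\end{enumerate}
\end{theorem}

On the non-acyclic domains of (i), the affine analogues of both the Bahri--Coron theorem and Struwe's compactness theorem therefore fail. We do not decide whether \eqref{eq:aff} is solvable whenever $H_{n-1}(\Omega;\mathbb Z)\ne0$. We also leave open Brezis's question for acyclic domains with nontrivial fundamental group.

\subsection*{Strategy of the proof}

The general scheme is that of \cite{BC}. Normalize the quotient so that $k$ separated bubbles have level $k$. If there is no solution, compactness can be lost only at integer levels. A nontrivial cycle $P\subset\Omega$ then forces every family of $k$-bubble test functions over $P$ to reach level $k$. One obtains a contradiction by constructing, for large $k$, a family that stays below this level.

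The new analytic point is the choice of that family. For a probability measure $\mu=\sum t_i\delta_{x_i}$ on $P$ and truncated bubbles $V_{x_i}$ of width $\lambda$, we replace the usual sum by
\[
w_\mu=\Bigl(\sum_it_iV_{x_i}^p\Bigr)^{1/p}.
\]
The energy is a convex function of $u^p$. This fact goes back to \cite{BBL,DS}, where it is used for uniqueness. It bounds the level of $w_\mu$ by $k+O(\lambda^m)$, with $m=(n-p)/(p-1)$, and no expansion is needed. Convexity is strict near the midpoint of two centers at distance $\ell$, which gains a multiple of $(\lambda/\ell)^m$. For large $k$ many centers must be close to each other, and the gain exceeds the loss caused by the boundary condition.

We also recast the topological argument of \cite{BC} as a statement about filtrations of a compact space. In this form it needs only a $C^1$ functional and an approximate location of the bubbles. It also applies to cycles that are not manifolds, over any field when the degree is odd. This is how odd torsion is reached.

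Section~\ref{sec:energy} contains the energy estimates. Section~\ref{sec:compact} proves a nonexistence lemma, the compactness result and Theorem~\ref{thm:3}(i). The remaining theorems are proved in Section~\ref{sec:proof}. The topological statement is proved in Appendix~\ref{app}.

\section{Energy estimates for superpositions of bubbles}\label{sec:energy}

\subsection{The quotients and their bubbles}\label{sec:setting}

Let $H$, $a$ and $E$ be as in Theorem~\ref{thm:2}. In the affine case we take $H=|\cdot|$ and $a=0$. Functions on $\Omega$ are extended by zero. Set
\[
\alpha=\frac{n-p}p,\qquad m=\frac{n-p}{p-1},\qquad q=\frac{p^*}p,
\]
so that $(m-\alpha)p=m$, $(m+1)p=n+m$ and $(q-1)\alpha=1$. Let $H^\circ$ be the dual norm of $H$, and let
\[
U(x)=c\bigl(1+H^\circ(x)^{p'}\bigr)^{-\alpha},\qquad U_{z,\lambda}(x)=\lambda^{-\alpha}U\bigl((x-z)/\lambda\bigr),\qquad S=\int_{\R^n}H(\nabla U)^p\,dx,
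\]
with $c>0$ chosen so that $\|U\|_{p^*}=1$. For the Euclidean norm, $S$ is the constant in \eqref{eq:sob}. By \cite[Theorem~1.1]{CFR}, the positive solutions of $-\Delta_p^Hu=u^{p^*-1}$ in $\dot W^{1,p}(\R^n)$ are exactly the functions $S^{\alpha/p}U_{z,\lambda}$.

On $\mathcal X=\{u\in W_0^{1,p}(\Omega):u_+\ne0\}$ consider the $C^1$ functionals
\[
\I(u)=\Bigl(\frac{E(u)}{S\|u_+\|_{p^*}^p}\Bigr)^{n/p},\qquad
\I_{\rm aff}(u)=\Bigl(\frac{\Eaff(u)^p}{S\|u_+\|_{p^*}^p}\Bigr)^{n/p}.
\]
The letter $\J$ denotes either one. By \eqref{eq:sob}, $\J\le\I$ in both cases. We measure variations at $u$ by
\[
\|\phi\|_u=\frac{\|\nabla\phi\|_p}{\|\nabla u\|_p}\quad\text{for }\I,\qquad
\|\phi\|_u=\max_{|\xi|=1}\frac{\|\partial_\xi\phi\|_p}{\|\partial_\xi u\|_p}\quad\text{for }\I_{\rm aff}.
\]
The second norm is affine invariant, and $\Eaff(\phi)\le\Eaff(u)\|\phi\|_u$. In both cases, on each sublevel set of $\J$,
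\begin{equation}\label{eq:finsler}
\|\nabla\phi\|_p\le\|\nabla u\|_p\|\phi\|_u,\qquad \|\phi\|_{p^*}\le C\|u_+\|_{p^*}\|\phi\|_u .
\end{equation}
The slope $G(u)=\sup\{\J'(u)\phi:\|\phi\|_u\le1\}$ is continuous on $\mathcal X$. A \emph{Palais--Smale sequence} is one with $\J(u_j)$ bounded and $G(u_j)\to0$.

An invertible affine map $g(x)=Lx+z$ acts by $g\cdot v=|\det L|^{-1/p^*}v\circ g^{-1}$. We call $g\cdot U$ a \emph{bubble} with center $z$. For $u\in\mathcal X$ and a tuple of bubbles $\mathbf W=(W_1,\dots,W_k)$, set
\[
\varrho(u,\mathbf W)=\Bigl\|k^{1/p^*}\frac u{\|u\|_{p^*}}-\sum_iW_i\Bigr\|_{p^*}+\sum_{i<l}\|\min\{W_i,W_l\}\|_{p^*},
\]
and let $\varrho_k(u)$ be the infimum over all $k$-tuples. A sequence is \emph{bubbling} if $\J(u_j)\to k$ and $\varrho_k(u_j)\to0$ for some integer $k\ge1$.

We shall use the equivalence
\begin{equation}\label{eq:div}
\|\min\{U,g_j\cdot U\}\|_{p^*}\to0\iff g_j\text{ leaves every compact set of the affine group}.
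\end{equation}
Indeed, along a convergent subsequence of $g_j$ the norm has a positive limit. Conversely, if $g_j$ diverges, then $|Q\cap g_jQ|/\max\{1,|\det L_j|\}\to0$ for every ball $Q$. The left side of \eqref{eq:div} follows by approximating $U$ with bounded functions of compact support. In this situation $g_j\cdot U\to0$ locally in measure, hence weakly in $L^{p^*}$.

\subsection{The test functions}

Fix a nonempty compact set $P\subset\Omega$ and $r_0>0$ such that $\{x:H^\circ(x-z)\le r_0\}\subset\Omega$ for all $z\in P$. Let $h_\lambda$ be the value of $U_{z,\lambda}$ where $H^\circ(x-z)=r_0$, and define
\[
V_z=c_\lambda\,(U_{z,\lambda}-h_\lambda)_+,\qquad \|V_z\|_{p^*}=1 .
\]
We have $h_\lambda\le C\lambda^{m-\alpha}$ and $\int U_{z,\lambda}^{p^*-1}=C\lambda^\alpha$. The inequality $(s-h)_+^{p^*}\ge s^{p^*}-p^*hs^{p^*-1}$ therefore gives $1\le c_\lambda\le1+C\lambda^m$. If $n<p^2$, then $mp<n$, and $U_{z,\lambda}\le C\lambda^{m-\alpha}|x-z|^{-m}$ gives $\int V_z^p\le C\lambda^m$. Under either hypothesis on $a$ we obtain, uniformly in $z\in P$ as $\lambda\to0$,
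\begin{equation}\label{eq:V}
E(V_z)\le S(1+C_0\lambda^m),\qquad \|V_z-U_{z,\lambda}\|_{p^*}\to0 .
\end{equation}

Let $\cP_k$ be the compact space of probability measures $\mu=\sum_{i=1}^kt_i\delta_{x_i}$ with $x_i\in P$ and $t_i\ge0$, in the weak topology. Put $\cP_0=\emptyset$ and $X_k=\cP_k\setminus\cP_{k-1}$. Define
\[
w_\mu=\Bigl(\int_PV_z^p\,d\mu(z)\Bigr)^{1/p}.
\]

\begin{lemma}\label{lem:convex}
Let $v_1,\dots,v_k\in W_0^{1,p}(\Omega)$ be nonnegative and $w=(\sum v_i^p)^{1/p}$. Then $w\in W_0^{1,p}(\Omega)$ and, almost everywhere,
\begin{equation}\label{eq:convex}
H(\nabla w)^p\le\sum_iH(\nabla v_i)^p,\qquad w^{p^*}\ge\sum_iv_i^{p^*}+(2^q-2)\max_{i<l}\min\{v_i,v_l\}^{p^*}.
\end{equation}
In particular, $E(w)\le\sum_iE(v_i)$.
\end{lemma}

\begin{proof}
The $\ell^p$ norm is Lipschitz, and $C^1$ away from zero. Hence $\nabla w=\sum(v_i/w)^{p-1}\nabla v_i$ where $w>0$, and $\nabla w=0$ almost everywhere else. The first inequality follows from the triangle inequality and H\"older's inequality. For the second, use superadditivity of $s^q$ and the bound $(s+t)^q-s^q\ge(2^q-1)t^q$ for $s\ge t\ge0$.
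\end{proof}

The formula for $\nabla w$ and dominated convergence show that $w$ depends continuously on $(v_1,\dots,v_k)$ in $W_0^{1,p}$. Since $\cP_k$ is a quotient of the product of $P^k$ and a simplex, the map $\mu\mapsto w_\mu$ is continuous from $\cP_k$ to $\mathcal X$. By Lemma~\ref{lem:convex} and \eqref{eq:V},
\begin{equation}\label{eq:upper}
\I(w_\mu)\le(1+C_0\lambda^m)^{n/p}\Bigl(\int w_\mu^{p^*}\Bigr)^{-\alpha},\qquad \int w_\mu^{p^*}\ge\sum_it_i^q\ge k^{1-q}.
\end{equation}

\begin{proposition}\label{prop:near}
Let $k\ge1$. Then $\I(w_\mu)\le k(1+C_0\lambda^m)^{n/p}$ for $\mu\in\cP_k$ and small $\lambda$. Moreover, for every $\varepsilon>0$ there is $\eta>0$ such that, if $\lambda<\eta$, $\mu=\sum_{i=1}^kt_i\delta_{x_i}$ and $\I(w_\mu)>k-\eta$, then
\[
\max_i|kt_i-1|<\varepsilon,\qquad \varrho\bigl(w_\mu,(U_{x_i,\lambda})_{i\le k}\bigr)<\varepsilon .
\]
\end{proposition}

\begin{proof}
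The first statement follows from \eqref{eq:upper}. For the second, consider a sequence with $\lambda\to0$ and $\liminf\I(w_\mu)\ge k$. By \eqref{eq:upper}, $\int w_\mu^{p^*}\to k^{1-q}$. Strict convexity of $s^q$ gives $t_i\to1/k$. Then \eqref{eq:convex} gives $\|\min\{V_{x_i},V_{x_l}\}\|_{p^*}\to0$ for $i\ne l$. Both $(\sum V_{x_i}^p)^{1/p}$ and $\sum V_{x_i}$ lie between $\max_iV_{x_i}$ and $\max_iV_{x_i}+\sum_{i<l}\min\{V_{x_i},V_{x_l}\}$. Hence $k^{1/p}w_\mu-\sum V_{x_i}\to0$ in $L^{p^*}$. Since $\|k^{1/p}w_\mu\|_{p^*}\to k^{1/p^*}$, the claim follows from \eqref{eq:V}.
\end{proof}

\subsection{A strict inequality for many bubbles}

\begin{lemma}\label{lem:pair}
There are $\ell_*,c_1>0$, independent of $\lambda$, with the following property. Let $x,y\in P$ with $\lambda\le|x-y|\le\ell_*$, let $s,t\in[1/2,2]$, and set $w=(sV_x^p+tV_y^p)^{1/p}$. Then
\[
E(w)\le sE(V_x)+tE(V_y)-c_1\bigl(\lambda/|x-y|\bigr)^m .
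\]
\end{lemma}

\begin{proof}
Set $\ell=|x-y|$ and $b=(x+y)/2$. If $\ell_*/r_0$ is small, then $U_{x,\lambda}$ and $U_{y,\lambda}$ are at least $2h_\lambda$ on $B(b,\ell/4)$. Since $H^\circ$ is even, $V_x(b)=V_y(b)$ and $\nabla V_x(b)=-\nabla V_y(b)=:\zeta$. Since $\ell\ge\lambda$, we have $|\zeta|\ge c\lambda^{m-\alpha}\ell^{-m-1}$. At the point $b$,
\[
H(\nabla w)^p=\Bigl(\frac{|s-t|}{s+t}\Bigr)^p(s+t)H(\zeta)^p\le\Bigl(\frac35\Bigr)^p\bigl(sH(\nabla V_x)^p+tH(\nabla V_y)^p\bigr).
\]
The profile $(1+r^{p'})^{-\alpha}$ and its derivative have logarithmic derivatives bounded by $C/r$. Also $\nabla H^\circ$ is continuous and homogeneous of degree zero. Hence the relative oscillations of $V_x$, $V_y$, $\nabla V_x$ and $\nabla V_y$ on $B(b,\kappa\ell)$ tend to zero with $\kappa$, uniformly in $x$, $y$ and $\lambda$. For a fixed small $\kappa$ it follows that
\[
sH(\nabla V_x)^p+tH(\nabla V_y)^p-H(\nabla w)^p\ge c|\zeta|^p\ge c\lambda^m\ell^{-n-m}\qquad\text{on }B(b,\kappa\ell).
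\]
The left side is nonnegative elsewhere by \eqref{eq:convex}, and the term containing $a$ is additive. Integration proves the lemma.
\end{proof}

\begin{proposition}\label{prop:strict}
There is $K\ge2$ such that $\max_{\mu\in\cP_K}\I(w_\mu)<K$ for all small $\lambda$.
\end{proposition}

\begin{proof}
Choose $\ell_0\le\ell_*$ with $c_1\ell_0^{-m}>4SC_0$. Partition $P$ into $N$ sets of diameter at most $\ell_0$, and let $K=2N$. Suppose that $\lambda$ is small and $\I(w_\mu)\ge K$. By Proposition~\ref{prop:near} we have $Kt_i\in[1/2,2]$, and the bubbles overlap so little that $|x_i-x_l|\ge\lambda$ for $i\ne l$.

Pair the atoms within each set of the partition. At most $N$ atoms remain single, so there are at least $K/4$ disjoint pairs. Write $Kw_\mu^p$ as the sum of the contributions of the pairs and of the single atoms. Lemmas~\ref{lem:convex} and~\ref{lem:pair} give
\[
KE(w_\mu)\le KS(1+C_0\lambda^m)-\frac K4c_1\ell_0^{-m}\lambda^m<KS .
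\]
Since $\int w_\mu^{p^*}\ge K^{1-q}$, we conclude that $\I(w_\mu)<K$, a contradiction.
\end{proof}

\section{Nonexistence and global compactness}\label{sec:compact}

\subsection{A Pohozaev obstruction without boundary regularity}

The next lemma is a version of the arguments of Esteban and Lions \cite{EL} and of \cite{MW}. We use difference quotients, so that Lipschitz boundaries are allowed. Here $H$ may be any norm that is $C^1$ away from zero, and $\A=\nabla(H^p/p)$.

\begin{lemma}\label{lem:poho}
Let $D\subset\R^n$ be a domain, and let $u\ge0$ belong to the closure of $C_c^\infty(D)$ in $\dot W^{1,p}(\R^n)$ and solve $-\Delta_p^Hu=u^{p^*-1}$ in $D$. Let $\varphi_t$ be the flow of $F(x)=Bx+b$, where $B=0$ or $D$ is bounded. Assume that $\varphi_t(D)\subset D$ for $t\ge0$ and that
\begin{equation}\label{eq:balance}
\int\A(\nabla u)\cdot B^T\nabla u\,dx=\frac{\tr B}n\int H(\nabla u)^p\,dx .
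\end{equation}
Assume also that $D$ is a Lipschitz epigraph in some ball $Q$ centered on $\partial D$, and that for some $c>0$ and all small $t>0$ the strip
\[
\Sigma_t=\{x\in D\cap Q:\dist(x,\partial D)<ct\}
\]
does not meet $\varphi_t(D)$. Then $u=0$.
\end{lemma}

\begin{proof}
Since $u^{p^*-p}\in L^{n/p}$, Moser's iteration in its critical form shows that $u$ is bounded; see \cite{Tr68,GV}. As $(p^*-1)p'>p^*$, it follows that $u^{p^*-1}\in L^{p'}$.

Let $u_t=\varphi_t\cdot u$, so that $\|u_t\|_{p^*}=\|u\|_{p^*}$. The quotient $(u_t-u)/t$ converges in $L^p$ as $t\to0$. Thus $t\mapsto\int u^{p^*-1}u_t$ is differentiable at zero. It is maximal there by H\"older's inequality, and hence
\[
\int u^{p^*-1}(u_t-u)\,dx=o(t).
\]
By a change of variables and \eqref{eq:balance},
\[
\int H(\nabla u_t)^p\,dx=e^{tp\tr B/n}\int H(e^{-tB^T}\nabla u)^p\,dx=\int H(\nabla u)^p\,dx+o(t).
\]
For $t\ge0$ the function $u_t-u$ is an admissible test function. Therefore
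\[
\int\Bigl(\tfrac1pH(\nabla u_t)^p-\tfrac1pH(\nabla u)^p-\A(\nabla u)\cdot\nabla(u_t-u)\Bigr)dx=o(t).
\]
The integrand is nonnegative by convexity. On $\Sigma_t$ we have $\nabla u_t=0$, and the integrand equals $H(\nabla u)^p/p'$. So $\int_{\Sigma_t}|\nabla u|^p=o(t)$.

Let $\psi\in C_c^\infty(Q)$ and $\chi_t=\min\{1,\dist(\cdot,\R^n\setminus D)/(ct)\}$. The part of $\Sigma_t$ in the support of $\psi$ has measure $O(t)$, so
\[
\Bigl|\int\psi\,\A(\nabla u)\cdot\nabla\chi_t\,dx\Bigr|\le Ct^{-1}\,o(t^{1/p'})\,t^{1/p}\to0 .
\]
Testing with $\psi\chi_t$ and letting $t\downarrow0$, we see that $u$ solves the equation in all of $Q$. It vanishes on an open subset of $Q$. The weak Harnack inequality \cite{Tr67} gives $u=0$ in $Q$, and then in $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}(i)]
Let $u$ solve \eqref{eq:aff}, and take $H=H_u$. Up to a constant, $\langle A_\xi(u)^{-n/p}\rangle$ is the volume of the unit ball of the norm $\xi\mapsto\|\partial_\xi u\|_p$. Hence, for every invertible matrix $L$,
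\[
\Bigl\langle\Bigl(\int|\xi\cdot L^T\nabla u|^p\,dx\Bigr)^{-n/p}\Bigr\rangle=|\det L|^{-1}\bigl\langle A_\xi(u)^{-n/p}\bigr\rangle .
\]
Differentiate along $L=I+tB$ and use \eqref{eq:Hu}. This gives
\[
n\int\A(\nabla u)\cdot B^T\nabla u\,dx=(\tr B)\,\Eaff(u)^p .
\]
The choice $B=I$ shows that $\Eaff(u)^p=\int H(\nabla u)^p$. So \eqref{eq:balance} holds for \emph{every} matrix $B$.

Since $F\cdot\nu\le0$, the forward flow of $F$ preserves $\overline\Omega$, and hence $\Omega$. The condition on $\Sigma_t$ holds near any boundary point at which $F\cdot\nu<0$. Lemma~\ref{lem:poho} gives $u=0$, a contradiction.

For the example, let $D'\subset\R^{n-1}$ be a tubular neighborhood of $\mathbb S^j$. Write $D'=\{f>0\}$, where $f$ is smooth and has zero as a regular value. The smooth domain $\Omega=\{(x',x_n):x_n^2<f(x')\}$ deformation retracts onto $D'$, and $F(x)=-x_ne_n$ has the required properties.
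\end{proof}

\subsection{Palais--Smale sequences}

For the Euclidean norm and smooth domains, the next result is contained in \cite{MW} combined with the classification theorem.

\begin{proposition}\label{prop:PS}
Let $\Omega$ be a bounded Lipschitz domain on which \eqref{eq:gen} has no solution. Then every Palais--Smale sequence of $\I$ has a bubbling subsequence.
\end{proposition}

\begin{proof}
Multiply $u_j$ by a positive constant so that $E(u_j)=\int(u_j)_+^{p^*}$. Both sides then equal $S^{n/p}\I(u_j)$, which is bounded above and away from zero. Thus $u_j$ is bounded in $W_0^{1,p}(\Omega)$, and
\[
-\Delta_p^Hu_j+a|u_j|^{p-2}u_j-(u_j)_+^{p^*-1}\to0\qquad\text{in }W^{-1,p'}(\Omega).
\]
Testing with the negative part shows that $(u_j)_-\to0$.

We apply Solimini's profile decomposition \cite{So}. Along a subsequence, it provides at most countably many nonzero profiles $v^i\in\dot W^{1,p}(\R^n)$ and similarities $g_j^i(x)=\lambda_j^ix+z_j^i$ with the following properties. The maps $(g_j^i)^{-1}g_j^l$ diverge for $i\ne l$, we have $(g_j^i)^{-1}\cdot u_j\rightharpoonup v^i$ and $\sum\|v^i\|_{p^*}^{p^*}<\infty$, and
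\[
\lim_{l\to\infty}\limsup_{j\to\infty}\Bigl\|u_j-\sum_{i\le l}g_j^i\cdot v^i\Bigr\|_{p^*}=0 .
\]

Fix one profile $v\ge0$, with parameters $\lambda_j,z_j$. The rescaled equations hold on $\Omega_j=(\Omega-z_j)/\lambda_j$. Their errors tend to zero in $W^{-1,p'}$, and their zero order terms are locally bounded in $L^1$. By the theorem of Boccardo and Murat \cite{BM}, the rescaled gradients converge almost everywhere, along a subsequence, on each ball that is eventually contained in $\Omega_j$. We may therefore pass to the limit in the equation on such balls. Since $v\ne0$ and $\Omega$ is bounded, both $\lambda_j$ and $\dist(z_j,\Omega)/\lambda_j$ are bounded. After passing to a subsequence there are three cases.

If $\lambda_j$ has a positive limit, a rescaling of $v$ is a nonzero nonnegative solution of the equation in \eqref{eq:gen}. It is positive by the weak Harnack inequality, contrary to our assumption.

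Suppose that $\lambda_j\to0$ and $\dist(z_j,\partial\Omega)/\lambda_j$ is bounded. The rescaled boundaries are uniformly Lipschitz graphs in a fixed direction $e$, so $\Omega_j$ converges locally to a Lipschitz epigraph $D$. The term containing $a$ disappears in the limit. The profile vanishes outside $D$, so translation in the direction $e$ shows that it lies in the closure of $C_c^\infty(D)$. Lemma~\ref{lem:poho} with $F=e$ gives $v=0$, which is impossible.

In the remaining case $\Omega_j$ exhausts $\R^n$. Then $v$ is a positive entire solution, and $v=S^{\alpha/p}U_{z,\lambda}$ by \cite{CFR}.

Every profile thus satisfies $\|v\|_{p^*}^{p^*}=S^{n/p}$. Their number $k$ is finite, and $k\ge1$ because $\|u_j\|_{p^*}$ does not tend to zero. By \eqref{eq:div} we obtain $\|u_j\|_{p^*}^{p^*}\to kS^{n/p}$ and $\varrho_k(u_j)\to0$. In particular, $\I(u_j)\to k$.
\end{proof}

\section{The deformation argument and proofs of the main theorems}\label{sec:proof}

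In this section $\Omega$ is a non-acyclic bounded Lipschitz domain. We use \v Cech cohomology with coefficients in a field $\F$, and we refer to \cite{Bre} for its standard properties. For a finite covering $\pi$, the transfer $\pi_!$ is the map induced by summation over the fibers. It commutes with pull-back.

\subsection{Choice of a cycle}

The homology of $\Omega$ is finitely generated. If $H_j(\Omega;\mathbb Z)$ is infinite for some $j\ge1$, then $H^j(\Omega;\mathbb Z_2)\ne0$. Otherwise some $H_j(\Omega;\mathbb Z)$ has an element of prime order $r$. Then both $H^j(\Omega;\mathbb Z_r)$ and $H^{j+1}(\Omega;\mathbb Z_r)$ are nonzero, and one of the two degrees is odd. In either case there are a field $\F$ and $d\ge1$ such that
\begin{equation}\label{eq:sign}
H^d(\Omega;\F)\ne0,\qquad (-1)^{d+1}=1\ \text{ in }\F .
\end{equation}

The inclusion $\Omega\subset\overline\Omega$ is a homotopy equivalence, and $\overline\Omega$ is a neighborhood retract. So there are $\delta>0$ and a class $\omega\in H^d(\Omega')$, where $\Omega'=\{\dist(\cdot,\Omega)<3\delta\}$, whose restriction to $\Omega$ is nonzero.

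Triangulate $\Omega$. Among the finite simplicial $d$-cycles $\gamma$ with $\omega(\gamma)\ne0$, choose one with the fewest simplices, and let $P$ be its support. If $D$ is an open $d$-simplex of $P$, then by minimality $\omega$ vanishes on all cycles of $P\setminus D$. Thus
\begin{equation}\label{eq:minimal}
\omega(\gamma)\ne0,\qquad \omega|_{P\setminus D}=0 .
\end{equation}
We use this set $P$ in Section~\ref{sec:energy}.

The pairs $(\mu,x)$, where $\mu\in X_k$ and $x$ is an atom of $\mu$, form a $k$-sheeted covering $\pi$ of $X_k$. With $e(\mu,x)=x$, define
\[
\omega_k=\pi_!\,e^*\omega\in H^d(X_k).
\]
The following statement is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:top}
Let $\emptyset=Z_0\subset Z_1\subset\dots\subset Z_K=\cP_K$ be compact sets with $\cP_k\subset Z_k$. Suppose that for each $1\le k\le K$ there is a class $\tau_k\in H^d(Z_k\setminus Z_{k-1})$ that agrees with $\omega_k$ on $\cP_k\setminus Z_{k-1}$. Then $Z_{K-1}\ne\cP_K$.
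\end{proposition}

\subsection{Locating the bubbles}

\begin{lemma}\label{lem:class}
Let $k\ge1$. For all small $\varepsilon>0$ there is a class $\sigma_k\in H^d(N_k)$ on the open set $N_k=\{u\in\mathcal X:\varrho_k(u)<\varepsilon\}$ with the following property. Let $Y\subset X_k$ and $\lambda>0$, and let $f:Y\to N_k$ be continuous with
\[
\varrho\bigl(f(\mu),(U_{x_i,\lambda})_{i\le k}\bigr)<\varepsilon\qquad\text{for all }\mu=\textstyle\sum t_i\delta_{x_i}\in Y .
\]
Then $f^*\sigma_k=\omega_k|_Y$. Moreover, $\varrho_k(u)>0$ for every $u\in\mathcal X$.
\end{lemma}

\begin{proof}
Consider sequences with $\varrho(u,\mathbf W)\to0$ and $\varrho(u,\mathbf W')\to0$, and write $W_i=g_i\cdot U$ with $g_i(x)=L_ix+z_i$. Since bubbles are positive and $u$ vanishes outside $\Omega$, we have $\|W_i\|_{L^{p^*}(\R^n\setminus\Omega)}\to0$. This forces $\|L_i\|\to0$. Otherwise, along a subsequence, $g_i^{-1}(\Omega)$ would lie in a slab of bounded width, which misses a fixed part of the mass of $U^{p^*}$. It follows that $\dist(z_i,\Omega)\to0$ and that $W_i\to0$ in measure on $\Omega$. The last fact proves that $\varrho_k(u)>0$ for each fixed $u$.

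By \eqref{eq:div}, $g_i^{-1}\cdot\sum_lW_l\rightharpoonup U$, and therefore $g_i^{-1}\cdot\sum_lW_l'\rightharpoonup U$. Pass to a subsequence along which each $g_i^{-1}g_l'$ converges or diverges. Again by \eqref{eq:div}, exactly one of these maps converges. For that index $l$ we have $\|W_i-W_l'\|_{p^*}\to0$ and $|z_i-z_l'|\to0$.

Consequently the following holds for small $\varepsilon<1/2$. Suppose that the open sets
\[
N_{\mathbf W}=\{u:\varrho(u,\mathbf W)<\varepsilon\}\qquad\text{and}\qquad N_{\mathbf W'}
\]
intersect. Then all centers lie within $\delta$ of $\Omega$, and there is a permutation $s$ with
\[
\|W_i-W'_{s(i)}\|_{p^*}<\tfrac1{10},\qquad |z_i-z'_{s(i)}|<\delta\qquad\text{for all }i .
\]
Two different entries of one tuple are at distance more than $1-\varepsilon>1/2$ in $L^{p^*}$. So $s$ is unique, it depends only on the two tuples, and these permutations satisfy the cocycle condition on triple intersections. They glue the sets $N_{\mathbf W}\times\{1,\dots,k\}$ into a $k$-sheeted covering $\pi:\widetilde N\to N_k$.

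Average the centers of the matched bubbles by a partition of unity on $N_k$. This gives a continuous map $\beta:\widetilde N\to\Omega'$ that is within $\delta$ of $z_i$ on $N_{\mathbf W}\times\{i\}$. Set $\sigma_k=\pi_!\beta^*\omega$.

Let $f$ be as in the statement. The bubbles $U_{x_i,\lambda}$ vary continuously with $\mu$, so the matching identifies $f^*\widetilde N$ with the covering of $Y$ by atoms. Under this identification $|\beta-e|\le\delta$. Hence $\beta$ and $e$ are homotopic in $\Omega'$, and $f^*\sigma_k=\omega_k|_Y$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:1}, \ref{thm:2} and \ref{thm:3}(ii)}

\begin{proposition}\label{prop:exist}
Each of the functionals $\J=\I$ and $\J=\I_{\rm aff}$ has a Palais--Smale sequence with no bubbling subsequence.
\end{proposition}

\begin{proof}
Assume, to the contrary, that
\begin{equation}\label{eq:H}
\text{every Palais--Smale sequence of $\J$ has a bubbling subsequence.}
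\end{equation}

\emph{Step 1: the flow.} A constant sequence is not bubbling, by Lemma~\ref{lem:class}. Hence $G>0$ on $\mathcal X$. A partition of unity gives a locally Lipschitz vector field $\Xi$ on $\mathcal X$ with
\[
\|\Xi(u)\|_u\le1,\qquad \J'(u)\Xi(u)\ge G(u)/2 .
\]
Let $\Theta_t$ be the flow of $-\Xi$. It decreases $\J$. By \eqref{eq:finsler}, along a trajectory $\|\nabla u\|_p$ grows at most exponentially and $\|u_+\|_{p^*}$ decays at most exponentially. So $\Theta_t$ is defined for all $t\ge0$. Since $G$ is integrable along each trajectory, each trajectory contains a Palais--Smale sequence. By \eqref{eq:H}, $\J\ge1$ on $\mathcal X$.

\emph{Step 2: the parameters.} Take $K$ from Proposition~\ref{prop:strict}. Take $\varepsilon$ so small that Lemma~\ref{lem:class} applies for all $1\le k\le K$; below, $k$ always lies in this range. By \eqref{eq:H} there is $g_0>0$ such that $G\ge g_0$ wherever $|\J-k|\le1/4$ and $\varrho_k\ge\varepsilon/2$. By \eqref{eq:finsler}, $\varrho_k$ is Lipschitz along trajectories in $\{\J\le K+1\}$, with some constant $\Lambda$. To pass from $\varrho_k=\varepsilon/2$ to $\varrho_k=\varepsilon$ within $\{|\J-k|\le1/4\}$, a trajectory must therefore lose energy at least $g_0\varepsilon/(4\Lambda)$. For small $\eta<1/4$ we conclude:
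\begin{enumerate}
\item[(a)] A trajectory that starts in $\{\varrho_k<\varepsilon/2\}$ remains in $N_k$ as long as it has stayed in $\{|\J-k|\le\eta\}$.
\end{enumerate}
Decrease $\eta$ if necessary, and then fix a small $\lambda$. Since $\J\le\I$, Propositions~\ref{prop:near} and~\ref{prop:strict} give:
\begin{enumerate}
\item[(b)] $\J(w_\mu)\le k+\eta$ on $\cP_k$. If $\mu\in\cP_k$ and $\J(w_\mu)>k-\eta$, then $\mu\in X_k$ and $\varrho(w_\mu,(U_{x_i,\lambda})_i)<\varepsilon/2$.
\item[(c)] $\max_{\cP_K}\J(w_\mu)<K$.
\end{enumerate}
Finally, we choose $T$ so large that the following hold:
\begin{enumerate}
\item[(d)] If $k-\eta\le\J(\Theta_tu)\le k+1-\eta$ for $0\le t\le T$, then $\Theta_Tu\in N_k$.
\item[(e)] $\J(\Theta_Tw_\mu)\le K-\eta$ for all $\mu\in\cP_K$.
\end{enumerate}
To justify (d), note that such a trajectory contains a point with $G\le2/T$. The only integer in $[k-\eta,k+1-\eta]$ is $k$. So for large $T$, \eqref{eq:H} gives $\J\le k+\eta$ and $\varrho_k<\varepsilon/2$ at that point, and (a) applies from then on. For (e), use (c): by \eqref{eq:H}, $G$ is bounded away from zero on $\{K-\eta\le\J\le\max_{\cP_K}\J(w_\mu)\}$.

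\emph{Step 3: the filtration.} Put $T_j=(K-j)T$. For $0\le k\le K$, define the nested compact sets
\[
Z_k=\bigl\{\mu\in\cP_K:\ \J(\Theta_{T_j}w_\mu)\le j+1-\eta\ \text{ for }k\le j\le K\bigr\}.
\]
We have $Z_0=\emptyset$ because $\J\ge1$. By (b), $\cP_k\subset Z_k$. By (e), $Z_{K-1}=\cP_K$.

If $\mu\in Z_k\setminus Z_{k-1}$, then $k-\eta<\J(\Theta_tw_\mu)\le k+1-\eta$ for $T_k\le t\le T_{k-1}$. By (d), the map $\mu\mapsto\Theta_{T_{k-1}}w_\mu$ sends $Z_k\setminus Z_{k-1}$ into $N_k$. Let $\tau_k$ be the pull-back of $\sigma_k$ by this map.

If $\mu\in\cP_k\setminus Z_{k-1}$, then $k-\eta<\J(\Theta_tw_\mu)\le k+\eta$ on the whole interval $[0,T_{k-1}]$. By (a) and (b), this part of the trajectory lies in $N_k$. So on $\cP_k\setminus Z_{k-1}$ our map is homotopic in $N_k$ to $\mu\mapsto w_\mu$. By (b) and Lemma~\ref{lem:class}, $\tau_k$ agrees with $\omega_k$ there. Proposition~\ref{prop:top} now gives $Z_{K-1}\ne\cP_K$, a contradiction.
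\end{proof}

For $\J=\I_{\rm aff}$, Proposition~\ref{prop:exist} is Theorem~\ref{thm:3}(ii). For $\J=\I$, Propositions~\ref{prop:exist} and~\ref{prop:PS} show that \eqref{eq:gen} has a solution. This proves Theorem~\ref{thm:2}. Theorem~\ref{thm:1} is the case $H=|\cdot|$, $a=0$.\qed

\appendix

\section{Filtrations of the space of barycenters}\label{app}

We prove Proposition~\ref{prop:top}. The combination of transfer and connecting homomorphism is the device of Bahri and Coron \cite{BC}, who used it for manifolds and $\mathbb Z_2$ coefficients.

For a compact pair $(Z,Z')$ we identify $H^*(Z,Z')$ with $H_c^*(Z\setminus Z')$, which is a module over $H^*(Z\setminus Z')$. The symbol $\partial^*$ denotes connecting homomorphisms. Choose open $d$-balls $D_1,\dots,D_K$ with disjoint closures in the simplex $D$ of \eqref{eq:minimal}. Each map $H_c^d(D_i)\to H_c^d(D)$ is an isomorphism. So, by \eqref{eq:minimal}, $\omega|_P$ is the image of a generator $o_i$ of $H_c^d(D_i)=H^d(P,P\setminus D_i)$.

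Let $\Delta$ be the open simplex of $k$ positive weights, and let $M=k(d+1)-1$. The set
\[
O_k=\Bigl\{\sum_{i=1}^kt_i\delta_{x_i}:x_i\in D_i,\ t_i>0\Bigr\}\cong D_1\times\dots\times D_k\times\Delta
\]
is an open $M$-cell in $X_k$. Let $\kappa_k\in H_c^M(X_k)$ be the image of a generator of $H_c^M(O_k)$. It is defined up to a nonzero scalar, and we ignore such scalars below.

\begin{lemma}\label{lem:A1}
The class $\kappa_k$ is nonzero.
\end{lemma}

\begin{proof}
Let $\widehat X\subset P^k\times\Delta$ be the open set on which the $k$ points are distinct. The symmetric group $\mathfrak S_k$ acts freely on it. Let $\Pi:\widehat X\to X_k$ be the quotient map, and consider the exact sequence of sheaves
\[
\bigoplus_{s\in\mathfrak S_k}\Pi_*\F\xrightarrow{\ s-1\ }\Pi_*\F\longrightarrow\F\longrightarrow0 .
\]
Since $X_k$ has dimension $M$, the functor $H_c^M(X_k;\cdot)$ is right exact. Hence $\Pi_!$ identifies $H_c^M(X_k)$ with the coinvariants of $H_c^M(\widehat X)$.

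Define a linear functional on $H_c^M(\widehat X)$ by extending to $P^k\times\Delta$ and evaluating on $\gamma\times\dots\times\gamma\times[\Delta]$. A transposition multiplies $\gamma\times\dots\times\gamma$ by $(-1)^d$ and $[\Delta]$ by $-1$. By \eqref{eq:sign} the functional is invariant, so it descends to $H_c^M(X_k)$. The class $\kappa_k$ is the transfer of $o_1\times\dots\times o_k\times\iota_\Delta$, where $\iota_\Delta$ generates $H_c^{k-1}(\Delta)$. On this class the functional takes the value $\pm\omega(\gamma)^k\ne0$.
\end{proof}

\begin{lemma}\label{lem:A2}
We have $\kappa_1=\omega_1$ and $\kappa_k=\omega_k\smile\partial^*\kappa_{k-1}$ for $k\ge2$, where $\partial^*$ belongs to the triple $(\cP_k,\cP_{k-1},\cP_{k-2})$.
\end{lemma}

\begin{proof}
The first statement holds because $X_1=P$ and $O_1=D_1$. For $k\ge2$, the set
\[
\mathcal O=\{\mu\in\cP_k:\mu(D_i)>0\text{ for all }i<k\}
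\]
is open, and $\mathcal O\cap\cP_{k-1}=O_{k-1}$. Put $Y=\mathcal O\cap X_k$, and let $o$ generate the top group of $H_c^*(O_{k-1})$. By naturality, $\partial^*\kappa_{k-1}$ is the extension by zero of the class $\partial^*o\in H_c^*(Y)$ defined by the pair $(\mathcal O,O_{k-1})$. It suffices to compute $\omega_k\smile\partial^*o$ in $Y$.

A measure in $Y$ has at most one atom in $\overline D_k$, and it has an atom in $D_k$ exactly when it belongs to $O_k$. Let $C\supset O_k$ be the closed subset of $Y$ on which there is an atom in $\overline D_k$. The map
\[
O_{k-1}\times[0,1)\times\overline D_k\to\mathcal O,\qquad(\mu,t,x)\mapsto(1-t)\mu+t\delta_x,
\]
is proper. It sends $\{t=0\}$ to $O_{k-1}$, and it sends $\{t>0\}$ homeomorphically onto $C$. By naturality of $\partial^*$,
\[
(\partial^*o)|_C=\pm\,o\times\iota\times1,
\]
where $\iota$ generates $H_c^1((0,1))$.

On the other hand, $\pi_!e^*o_k$ is a class in $H^d(Y,Y\setminus O_k)$ whose image in $H^d(Y)$ is $\omega_k$. Over $C$, only the sheet of the atom in $\overline D_k$ contributes to the transfer. So this class restricts on $C$ to $1\times1\times o_k$.

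Its product with $\partial^*o$ lies in $H_c^*(Y,Y\setminus O_k)=H_c^*(O_k)$. Restriction to $(C,C\setminus O_k)$ is the identity on this group, so the product can be computed in $C$. It equals $\pm\,o\times\iota\times o_k$, which generates $H_c^M(O_k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
Define classes $\theta_k\in H^*(Z_k,Z_{k-1})$ by
\[
\theta_1=\tau_1,\qquad \theta_k=\tau_k\smile\partial^*\theta_{k-1},
\]
using the triples $(Z_k,Z_{k-1},Z_{k-2})$. The restriction map $R_k:H^*(Z_k,Z_{k-1})\to H^*(\cP_k,\cP_{k-1})$ commutes with $\partial^*$. It is the composition
\[
H_c^*(Z_k\setminus Z_{k-1})\longrightarrow H_c^*(\cP_k\setminus Z_{k-1})\longrightarrow H_c^*(X_k)
\]
of restriction to a closed subset and extension by zero from an open subset. Both maps respect the module structures, and $\tau_k=\omega_k$ on the middle space. Therefore $R_1\theta_1=\omega_1$ and
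\[
R_k\theta_k=\omega_k\smile\partial^*R_{k-1}\theta_{k-1}.
\]
By induction and Lemma~\ref{lem:A2}, $R_k\theta_k=\kappa_k$. By Lemma~\ref{lem:A1}, $\theta_K\ne0$. Hence $Z_{K-1}\ne Z_K=\cP_K$.
\end{proof}

\end{document}
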